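\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ve}{\varepsilon}
\newcommand{\tG}{\widetilde G}

\begin{document}

\title[Schubert varieties and supersingular representations]{Schubert varieties and supersingular representations:\\ a restriction theorem for loop groups}
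\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split, simply connected, almost simple group, and let $F=\F_q(\!(t)\!)$ be of characteristic $p$. We prove that a section of a dominant line bundle of level at most $q-1$ on the affine flag variety is determined by its values at the rational points. We deduce that the simple integrable highest weight modules of level $q-1$ stay irreducible on $G(F)$, and that they are admissible and supersingular. For $\SL_2$ and odd $p$ we compute their characters. For $p\geq 7$ their Gelfand--Kirillov dimension lies strictly between $2$ and $3$, which answers a question of Henniart and Vign\'eras in the negative. As a global application, generalized theta functions of level $q-1$ embed into the space of mod $p$ automorphic forms which are supersingular at every place.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

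The affine flag variety of a reductive group $G$ over $\F_q$ supports two representation theories in characteristic $p$. Sections of line bundles on its Schubert varieties give the highest weight modules of the Kac--Moody group. Functions on its rational points give smooth representations of the locally compact group $G(\F_q(\!(t)\!))$, which are the objects of the mod $p$ Langlands program. For finite flag varieties, the two theories are tied together by Steinberg's restriction theorem \cite{Ste63}.

On the geometric side, the work of Mathieu \cite{Mat88,Mat89}, Faltings \cite{Fal03} and Haines--Louren\c{c}o--Richarz \cite{HLR24} gives good control of Schubert varieties in positive characteristic, and Cass \cite{Cas22} has related their singularities to the mod $p$ Satake transform. On the smooth side, the classification of irreducible admissible representations reduces to the supersingular ones \cite{AHHV17}. These have been classified for $\GL_2(\Q_p)$ \cite{Bre03} and its close relatives. For other groups, the constructions of Pa\v{s}k\={u}nas \cite{Pas04} and Herzig--Kozio\l--Vign\'eras \cite{HKV20} (the latter for $p$-adic fields) find them as subquotients of large representations, and do not determine their size. We show here that Kac--Moody modules are themselves supersingular representations.

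Let $G$ be split, simply connected and almost simple, let $q=p^f$, $F=\F_q(\!(t)\!)$ and $k=\bar\F_p$. Let $I_1\subset G(F)$ be the standard pro-$p$ Iwahori subgroup. A dominant affine weight $\La$ defines a line bundle $\cL_\La$ on the affine flag variety $\Fl$ over $k$. The Schubert varieties $S_w\subset\Fl$ give rise to the Weyl module
\[
V(\La)=\operatorname{colim}_w H^0(S_w,\cL_\La)^\vee ,
\]
whose simple highest weight quotient we denote by $L(\La)$. Both are smooth representations of a central extension $\tG$ of $G(F)$ by $\F_q^\times$. The subgroup $\F_q^\times$ acts by $z\mapsto z^\ell$, where $\ell$ is the level of $\La$.

\begin{thm}[Thm.~\ref{span}, Thm.~\ref{restriction}]\label{main}
Assume $1\leq \ell\leq q-1$.
\begin{enumerate}
\item A section of $\cL_\La$ on $\Fl$ which vanishes on $\Fl(\F_q)$ is zero.
\item The representation $L(\La)$ of $\tG$ is irreducible and admissible. Its $I_1$-invariants are the highest weight line.
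\item If $\ell=q-1$, then $L(\La)$ is a supersingular representation of $G(F)$. Its isomorphism class determines $\La$ up to multiples of the null root.
\end{enumerate}
\end{thm}

There is no restriction on $p$. In particular $G(F)$ has supersingular representations, as was expected in \cite{HKV20}, but the content of the theorem is their identification. For example, take $q=2$ and $G=E_8$. The basic Weyl module is simple by \cite{DKK89}. So the reduction modulo $2$ of the $E_8$ lattice vertex algebra, with graded pieces of dimensions $1,248,4124,\dots$, is an irreducible admissible supersingular representation of $E_8(\F_2(\!(t)\!))$.

The idea behind (1) is as follows. The rational points of a root subgroup do not see a single divided power $e_\be^{(n)}$, but only the sum of the $e_\be^{(m)}$ with $m\equiv n$ modulo $q-1$. Root strings in $V(\La)$ are arbitrarily long, so the extra terms do not vanish. However, the affine Weyl group consists of rational points and moves every weight into an alcove of size $\ell$. Seen from there, the extra terms have weights of larger norm when $\ell<q-1$, and we conclude by descending induction on the norm. The level $q-1$, which is the one relevant to $G(F)$, is the limiting case and needs a second argument.

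The theorem makes Kac--Moody theory available for the study of supersingular representations. We carry this out for $\SL_2$. Let $K_n$ be the $n$-th principal congruence subgroup, and put
\[
c_p=\frac{p+1}{4\sin^2\frac{\pi}{2(p+1)}}\;>\;\frac{(p+1)^3}{\pi^2}.
\]

\begin{thm}[Thm.~\ref{weyl}, Cor.~\ref{tensor}, Props.~\ref{lower} and \ref{upper}]\label{sl2}
Let $G=\SL_2$, let $p$ be odd, and let $\La$ be dominant of level $q-1$. Up to a multiple of the null root, write $\La=\sum_{j<f}p^j\la_j$ with $\la_j$ dominant of level $p-1$.
\begin{enumerate}
\item One has $L(\La)\cong\bigotimes_j V(\la_j)^{[j]}$, where $[j]$ denotes the $j$-th Frobenius twist. Thus the character of $L(\La)$ is a product of dilated Weyl--Kac characters.
\item There is a constant $A>0$ such that for all $n\geq 1$,
\[
A\cdot c_p^{fn}\;\leq\;\dim_k L(\La)^{K_n}\;\leq\; q^{2n-2}\Big(\frac{q(q+1)}2\Big)^{\lceil n/2\rceil}.
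\]
\end{enumerate}
\end{thm}

Part (1) is special to the level, since many affine Weyl modules are reducible \cite{Mat96,Lai16}. Part (2) should be compared with the $p$-adic case. There the invariants of an admissible representation grow like $p^{dn}$ for an integer $d$ \cite{EP20}, and $d=1$ for supersingular representations of $\GL_2(\Q_p)$ \cite{Mor13}. Henniart and Vign\'eras \cite[Question 1.1]{HV23} ask whether, for an admissible representation of finite length and a local field of either characteristic, the dimension of the $K_n$-invariants is eventually a polynomial in $p^n$. As $c_p>p^2$ for $p\geq7$, we obtain:

\begin{cor}
In Theorem \ref{sl2}, let $p\geq 7$. Then all limit points of $\frac1n\log_q\dim L(\La)^{K_n}$ lie in the open interval $(2,3)$. In particular, the question of Henniart--Vign\'eras has a negative answer for irreducible admissible representations of $\SL_2(\F_p(\!(t)\!))$.
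\end{cor}

These representations also occur globally. Let $C/\F_q$ be a smooth, projective, geometrically connected curve of genus $g$ with a rational point, and let $\cL$ be the positive generator of $\operatorname{Pic}(\Bun_G)$. The $(q-1)$-st power of an $\F_q$-line is canonically trivial. Hence a section $s$ of $\cL^{q-1}$ defines a function $f_s\colon\Bun_G(\F_q)\to k$, that is, an unramified mod $p$ automorphic form.

\begin{thm}[Section \ref{global.sec}]\label{global}
\leavevmode
\begin{enumerate}
\item The map $s\mapsto f_s$ is injective on $H^0(\Bun_{G,k},\cL^{q-1})$. The dimension of this space is at least the Verlinde number for $G$ of genus $g$ and level $q-1$.
\item Each $f_s$ is supersingular at every place of $C$: it is killed by the Hecke operators given by the characteristic functions of the Schubert varieties $\Gr_{\leq\nu}$, $\nu\neq0$.
\item At a rational place, the representation generated by $f_s$ is a quotient of $V((q-1)\La_0)$. It is $L((p-1)\La_0)$ if $G=\SL_2$, $q=p$ is odd and $s\neq0$.
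\end{enumerate}
\end{thm}

For $\SL_2$ and $g\geq2$, the Verlinde number is asymptotic to $2\zeta(2g-2)(2\pi^2)^{1-g}q^{3g-3}$ as $q\to\infty$. This is a positive proportion of the mass of $\Bun_G(\F_q)$.

We do not treat levels above $q-1$. We also do not know whether the lower bound in Theorem \ref{sl2} (2) is the exact rate of growth.

\subsection{Leitfaden}
Theorem \ref{main} is proved in Sections \ref{span.sec} and \ref{ss.sec}. Section \ref{weyl.sec} shows that the Weyl modules of level $p-1$ for $\SL_2$ are simple, using a vanishing result from Appendix \ref{app}. The growth of invariants is estimated in Section \ref{growth.sec}. Section \ref{global.sec} proves Theorem \ref{global}. Apart from the last assertion of that theorem, it depends only on Section \ref{span.sec}.

\subsection{Conventions on Kac--Moody modules}\label{conv}
Fix a maximal torus $T$ and a Borel subgroup of $G$, with highest root $\theta$. The affine algebra has simple roots $\al_0=\delta-\theta,\al_1,\dots,\al_r$, coroots $h_i$, weight lattice $P=\bigoplus\Z\La_i\oplus\Z\delta$ and Weyl group $W$. We put $\rho=\sum\La_i$ and normalize the invariant form by $|\theta|^2=2$. The level of $\La$ is $\langle\La,c\rangle$, where $c=\sum a_i^\vee h_i$ with all $a_i^\vee\geq1$.

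Let $U_\Z$ be the integral form of the enveloping algebra given by the divided powers $e_\be^{(n)}$ of the real root vectors, and write $f_i=e_{-\al_i}$. For dominant $\La$, let $V_\Z(\La)=U_\Z^-v$ be the lattice generated by a highest weight vector $v$ of the simple module over $\Q$, and put $V(\La)=V_\Z(\La)\otimes k$. There is a symmetric contravariant form with $\langle v,v\rangle=1$, for which $e_\be^{(n)}$ is adjoint to $e_{-\be}^{(n)}$. The quotient of $V(\La)$ by its radical is $L(\La)$.

We use the following results of \cite{Mat88,Mat89,Fal03}; see \cite[Thm.~1.4, \S4]{HLR24}. Since $G$ is simply connected, $\Fl$ is the colimit of its Schubert varieties and agrees with the Kac--Moody flag variety. One has $H^{>0}(S_w,\cL_\La)=0$, and $H^0(S_w,\cL_\La)^\vee$ is the Demazure submodule of $V(\La)$. The central extension of the loop group by $\Gm$ acts on $V(\La)$, with root subgroups acting by $x_\be(a)=\sum a^ne_\be^{(n)}$. A section of $\cL_\La$ on $\Fl$ is a linear form on $V(\La)$, and its value at the translate of the base point by $g$ is its value on $gv$.

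We let $\tG$ be the group of $\F_q$-points of the central extension. It acts smoothly, and contains representatives $\dot w$ of the elements of $W$, which permute the weight spaces. The pro-$p$ group $I_1$ lifts uniquely to $\tG$.

\section{Rational points span the Weyl module}\label{span.sec}

Let $\La$ be dominant of level $1\leq\ell\leq q-1$, and write $V=V(\La)$. For a real root $\be$ and $n\geq1$, the operator
\begin{equation}\label{D}
D_{\be,n}:=-\sum_{a\in\F_q^\times}a^{-n}\big(x_\be(a)-1\big)\;=\sum_{m\geq1,\ m\equiv n\ (q-1)}e_\be^{(m)}
\end{equation}
comes from the augmentation ideal of $k[\tG]$. For any weight $\mu$ and $m\in\Z$ we have
\begin{equation}\label{norm}
|\mu+m\be|^2-|\mu|^2=m\big(m+\langle\mu,\be^\vee\rangle\big)|\be|^2.
\end{equation}
The norms $|\mu|^2$ of the weights of $V$ form a discrete set bounded above by $|\La|^2$ \cite[Prop.~11.4]{Kac90}. Hence every non-empty $W$-stable set of weights of $V$ contains a dominant weight of maximal norm.

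\begin{lem}\label{current}
Let $a=\pm\theta$, and put $E_j=e_{a+j\delta}$ for $j\in\Z$. These operators commute. For $m>\ell$ and $N\in\Z$ one has on $V$
\begin{equation}\label{rel}
\sum_{\sum m_j=m,\ \sum jm_j=N}\ \prod_jE_j^{(m_j)}=0,
\end{equation}
the sum being finite on each vector. In particular, $-E_j^{(m)}$ is a sum of monomials each of which contains a factor $E_{j'}^{(m')}$ with $j'>j$ and $1\leq m'<m$.
\end{lem}
\begin{proof}
Over $\Q$, one has $(\sum_j E_jz^j)^{\ell+1}=0$ on integrable highest weight modules of level $\ell$; see \cite{LP85} or \cite[\S6.6]{LL04}. Dividing the $m$-th power by $m!$ gives \eqref{rel} on $V_\Z(\La)$. For the last assertion, take $N=mj$.
\end{proof}

\begin{lem}\label{quot}
Let $\Pi\subsetneq V$ be a $\tG$-stable subspace containing $v$. Then $\ell=q-1$, and $V/\Pi$ has a non-zero $G(F)$-invariant vector.
\end{lem}
\begin{proof}
The set of weights $\mu$ with $V_\mu\not\subset\Pi$ is $W$-stable. Choose a dominant $\mu$ of maximal norm in it. As $\mu\neq\La$ and $U^-_\Z$ is generated by the $f_i^{(n)}$, there is a vector $x=f_i^{(n)}y\notin\Pi$ with $n\geq1$ and $y\in V_{\mu+n\al_i}$. By \eqref{norm} we have $y\in\Pi$, and so $D_{-\al_i,n}y\in\Pi$.

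The components of $D_{-\al_i,n}y$ have weights $\mu+j(q-1)\al_i$ with $j\in\Z$, and $x$ is the component for $j=0$. We have $0\leq\langle\mu,h_i\rangle\leq\ell\leq q-1$. By \eqref{norm}, the weights with $j\neq0$ have larger norm than $\mu$, unless $j=-1$ and $\langle\mu,h_i\rangle=q-1$. Since $x\notin\Pi$, this exception occurs. Therefore $\ell=q-1$ and $\langle\mu,h_{i'}\rangle=0$ for $i'\neq i$. Moreover, $x$ is congruent modulo $\Pi$ to a vector $x'$ of weight $s_i\mu$.

Let $\bar x$ be the class of $x$ in $V/\Pi$, and let $a\in\F_q$. Applying \eqref{norm} to $\mu$ shows that $\bar x$ is fixed by $x_{\al_{i'}}(a)$ for all $i'$, and by $x_{-\al_{i'}}(a)$ for $i'\neq i$. Applying it to $s_i\mu$ and the representative $x'$ shows that $\bar x$ is fixed by $x_{-\al_i}(a)$ as well. So $\bar x$ is fixed by $x_\be(a)$ for every real root $\be$. The stabilizer of $\bar x$ in $G(F)$ is open, hence closed. It thus contains the $F$-points of all root subgroups of $G$, and these generate $G(F)$.
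\end{proof}

\begin{lem}\label{coinv}
Every $\tG$-invariant linear form $\varphi$ on $V$ is zero.
\end{lem}
\begin{proof}
Otherwise, choose a dominant $\mu$ of maximal norm with $\varphi(V_\mu)\neq0$. Put $\be_j=\theta+j\delta$ and $E_j=e_{\be_j}$. We claim that
\begin{equation}\label{kill}
\varphi\big(E_j^{(m)}V_{\mu-m\be_j}\big)=0\qquad\text{for all }j,m\geq1.
\end{equation}
Let $m\leq q-1$ and $y\in V_{\mu-m\be_j}$. Then $\varphi(D_{\be_j,m}y)=0$ by invariance. The components of $D_{\be_j,m}y$ other than $E_j^{(m)}y$ have weights in $\mu+\Z_{>0}\be_j$, so $\varphi$ kills them by \eqref{norm}. This proves \eqref{kill} for $m\leq q-1$. For $m\geq q$ it follows from Lemma \ref{current} by induction on $m$.

Now $\bigoplus_nV_{\mu+n\be_1}$ is a finite dimensional rational module for the group $\SL_2$ attached to $\be_1$. By \eqref{kill}, the form $\varphi|_{V_\mu}$ is a highest weight vector in the dual module. Its weight is $-\langle\mu,\be_1^\vee\rangle\leq-\ell<0$, which is impossible.
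\end{proof}

\begin{thm}\label{span}
The orbit $\tG v$ spans $V$. Equivalently, a section of $\cL_\La$ vanishing on $\Fl(\F_q)$ is zero.
\end{thm}
\begin{proof}
The two assertions are equivalent because $\tG$ is transitive on $\Fl(\F_q)$. Let $\Pi$ be the span, and suppose that $\Pi\neq V$. Then $\ell=q-1$ by Lemma \ref{quot}. Let $\Pi'\subset V$ be the preimage of $(V/\Pi)^{G(F)}$.

If $x\in V$ is invariant modulo $\Pi'$, then $g\mapsto gx-x$ is a homomorphism $G(F)\to\Pi'/\Pi$. It is trivial because $G(F)$ is perfect, so $x\in\Pi'$. Thus $V/\Pi'$ has no non-zero invariants, and Lemma \ref{quot} gives $\Pi'=V$. Then $V/\Pi$ is a non-zero trivial representation, contradicting Lemma \ref{coinv}.
\end{proof}

\section{Supersingular representations}\label{ss.sec}

We keep the assumptions of Section \ref{span.sec}. Once Theorem \ref{span} is known, we can adapt the Curtis--Richen theory of finite groups with a split BN-pair \cite{Cur70} (compare also \cite{Sin12}). The Birkhoff decomposition replaces the missing longest element. Let $\Gamma^-\subset\tG$ be the subgroup generated by the $x_{-\be}(a)$ with $\be>0$ real and $a\in\F_q$.

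\begin{lem}\label{cyclic}
One has $V(\La)=k[\Gamma^-]v$.
\end{lem}
\begin{proof}
By Theorem \ref{span} and the Birkhoff decomposition (see \cite[\S4]{HLR24}), we have $V(\La)=\sum_wk[\Gamma^-]\dot wv$. We show that $\dot wv\in k[\Gamma^-]v$ by induction on the length. The polynomial $a\mapsto x_{-\al_i}(a)v$ has degree $\langle\La,h_i\rangle<q$. So its leading coefficient $\pm\dot s_iv$ is a linear combination of its values on $\F_q$. If $ws_i>w$, then $w\al_i>0$, and applying $\dot w$ gives $\dot w\dot s_iv\in k[\Gamma^-]\dot wv$.
\end{proof}

\begin{thm}\label{restriction}
The representation $L(\La)$ of $\tG$ is irreducible and admissible, and $L(\La)^{I_1}=kv$. If $\ell=q-1$, it is a supersingular representation of $G(F)$ which determines all $\langle\La,h_i\rangle$.
\end{thm}
\begin{proof}
Let $x\in L(\La)^{I_1}$. The adjoint of any $\gamma\in\Gamma^-$ lies in $I_1$, so $\langle x,\gamma v\rangle=\langle x,v\rangle$. The same holds for $v$ in place of $x$. By Lemma \ref{cyclic}, the vector $x-\langle x,v\rangle v$ is orthogonal to $L(\La)$, hence zero. Thus $L(\La)^{I_1}=kv$.

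A non-zero smooth $k$-representation of a pro-$p$ group has non-zero invariants. So every non-zero subrepresentation contains $v$, and equals $L(\La)$ by Theorem \ref{span}. For the same reason, the map $L(\La)\to C^\infty(I_1,k)$, $x\mapsto(g\mapsto\langle gx,v\rangle)$, is injective. This gives admissibility.

Let $\ell=q-1$ and $m_i=\langle\La,h_i\rangle$. The pro-$p$ Iwahori--Hecke algebra acts on $kv$ by a character. For $z\in\F_q^\times$, the element $h_i(z)\in T(\F_q)$ acts by $z^{m_i}$. The generator $T_{s_i}$ sends $v$, up to sign, to
\[
\sum_{a\in\F_q}x_{\al_i}(a)f_i^{(m_i)}v=\sum_{j=0}^{m_i}\Big(\sum_{a\in\F_q}a^j\Big)f_i^{(m_i-j)}v,
\]
which is non-zero exactly if $m_i=q-1$. So the character determines all $m_i$.

If $T(\F_q)$ acts trivially, then one $m_i$ equals $q-1$ and the others vanish. Hence the character is neither the trivial character (all $T_{s_i}=0$) nor the sign character (all $T_{s_i}=-1$). Since $G$ is simply connected and almost simple, all other characters are supersingular \cite[Thm.~5.14]{Oll14}. Finally, an irreducible admissible representation is supersingular if and only if its module of $I_1$-invariants is \cite[Thm.~5.3]{OV18}.
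\end{proof}

\section{Weyl modules of level $p-1$ for $\SL_2$}\label{weyl.sec}

In this section $G=\SL_2$ and $p$ is odd. Put $R=\Z_{(p)}$ and $\kappa=p+1$.

\begin{thm}\label{weyl}
If $\la$ is dominant of level $p-1$, then $V(\la)=L(\la)$.
\end{thm}

We compute the discriminant of the contravariant form, in the spirit of Jantzen's sum formula \cite{Jan77}. The use of Euler characteristics of torsion modules follows Andersen--Kulkarni \cite{AK08}. The terms will cancel because $p\equiv-1$ modulo $\kappa$.

\subsection{The determinant for Verma modules}
Let $M(\nu)$ be the Verma module over $R$, and let $\mathcal P(\eta)$ be the rank of $(U_\Z^-)_{-\eta}$.

\begin{lem}\label{det}
Up to a unit, the determinant of the contravariant form on $M(\nu)_{\nu-\eta}$ is
\[
\prod_{\be>0\ \mathrm{real}}\ \prod_{n\geq1}\Big(\frac{\langle\nu+\rho,\be^\vee\rangle-n}{n}\Big)^{\mathcal P(\eta-n\be)}\cdot\prod_{m,n\geq1}\big(2\langle\nu+\rho,c\rangle\big)^{\mathcal P(\eta-mn\delta)}.
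\]
\end{lem}
\begin{proof}
Up to a rational constant, this is the formula of Kac--Kazhdan \cite[Thm.~1]{KK79}. We find the constant from the part of top degree in $\nu$.

First use the $\Q$-basis of ordered monomials $\prod e_{-\be}^{(n_\be)}\prod_m(h_1\otimes t^{-m})^{r_m}$. As in \cite{KK79}, the top degree part of the determinant is the product of the top degree parts of the diagonal entries, which are
\[
\prod_\be\frac{\langle\nu,\be^\vee\rangle^{n_\be}}{n_\be!}\cdot\prod_m r_m!\,\big(2m\langle\nu,c\rangle\big)^{r_m}.
\]
Regard the $h_1\otimes t^{-m}$ as power sums. By the theorem of Garland and Mitzman \cite[Thm.~4.2.6]{Mit85}, one gets a basis of $U_\Z^-$ on replacing their monomials by a $\Z$-basis of the ring of symmetric functions. The Hall inner product on that ring is unimodular, and the monomials in the power sums are orthogonal of norm $\prod r_m!\,m^{r_m}$. So the change of basis removes exactly these factors from the determinant.

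Finally, $\mathcal P(\eta-n\be)$ monomials have $n_\be\geq n$, and $\mathcal P(\eta-mn\delta)$ monomials have $r_m\geq n$. This gives the top degree part of the stated product.
\end{proof}

\subsection{Euler characteristics}
Fix $\la$ as in Theorem \ref{weyl} and a dominant weight $\mu<\la$. Let $N$ be a graded $U_R^-$-module with finitely generated weight spaces and weights $\leq\la$. Let $C(N)$ be the part of weight $\mu$ of the normalized bar complex computing $\operatorname{Tor}^{U_R^-}_*(R,N)$. It is a bounded complex of finite $R$-modules, it is exact in $N$, and it involves only the weights $\geq\mu$ of $N$. If its homology is torsion, we put
\[
\chi(N)=\sum_i(-1)^i\operatorname{length}H_i(C(N)).
\]
For a formal character $\xi$, let $[\xi]_\mu$ be the coefficient of $e^\mu$ in $\xi/\ch U_\Q^-$. If $N$ is torsion and $\ch N$ records the lengths of its weight spaces, then counting lengths in the bar complex gives
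\begin{equation}\label{tors}
\chi(N)=[\ch N]_\mu .
\end{equation}

Let $\Omega=\{\nu\leq\la:|\nu+\rho|^2=|\la+\rho|^2\}$. Note that $\mu\notin\Omega$, since
\[
2d:=|\la+\rho|^2-|\mu+\rho|^2=(\la-\mu,\la+\mu+2\rho)>0 .
\]
By a \emph{lattice} we mean a graded $U_R$-module $N$ with finite free weight spaces and weights $\leq\la$, such that the simple subquotients of $N_\Q$ have highest weights in $\Omega$. Examples are $V_R(\la)$ and the $M(\nu)$ for $\nu\in\Omega$, by the Casimir operator. The contravariant dual $N^\vee$ of a lattice is a lattice.

For $\nu\in\Omega$, the complex $C(M(\nu))$ is exact, because $M(\nu)$ is free over $U_R^-$ and $\nu\neq\mu$. For any lattice $N$, the module $N_\Q$ has a finite filtration whose subquotients are simple or have no weight $\geq\mu$ \cite[Lem.~9.6]{Kac90}. By induction on the highest weight, it follows that $C(N)_\Q$ is exact. So $\chi(N)$ is defined.

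\begin{lem}\label{alt}
Let $Q$ be the cokernel of the contravariant form $V_R(\la)\to V_R(\la)^\vee$. Then
\[
[\ch Q]_\mu=\sum_{w\in W}\operatorname{sgn}(w)\,\chi\big(M(w(\la+\rho)-\rho)^\vee\big).
\]
\end{lem}
\begin{proof}
Put $\psi(N)=\chi(N)+\chi(N^\vee)$. If $N'\subset N$ are lattices with $N'_\Q=N_\Q$, then $N/N'$ and $N'^\vee/N^\vee$ have the same character, so $\psi(N)=\psi(N')$ by \eqref{tors}. Passing to intersections, we see that $\psi(N)$ depends only on $N_\Q$. It is additive in short exact sequences, so it is a linear function of the part of $\ch N_\Q$ in weights $\geq\mu$. The Weyl--Kac formula now gives
\[
\psi(V_R(\la))=\sum_w\operatorname{sgn}(w)\,\psi\big(M(w(\la+\rho)-\rho)\big).
\]
We have seen that $\chi$ vanishes on these Verma modules. It vanishes on $V_R(\la)$ by Proposition \ref{vanish} and Nakayama's lemma. Hence $\psi(V_R(\la))=\chi(Q)$, and we conclude by \eqref{tors}.
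\end{proof}

\begin{lem}\label{verma}
Let $\nu\in\Omega$. If $\nu=\mu+n\be$ for a positive real root $\be$ and $n\geq1$, then
\[
\chi(M(\nu)^\vee)=v_p(n')-v_p(n),\qquad\text{where } n'=n+\langle\mu+\rho,\be^\vee\rangle.
\]
Otherwise $\chi(M(\nu)^\vee)=0$.
\end{lem}
\begin{proof}
Replace $(\nu,\mu)$ by $(\nu+p^s\rho,\mu+p^s\rho)$ with $s\gg0$. In PBW bases, the differentials of $C(M(\nu)^\vee)$ are polynomial in $\nu$, so this is a small $p$-adic perturbation of the complex. It does not change $\chi$. Indeed, the ranks of the differentials cannot drop, and they cannot rise because the original complex is rationally exact. So the elementary divisors are preserved.

After the replacement, Lemma \ref{det} shows that $M(\nu)\to M(\nu)^\vee$ is injective in the finitely many relevant weights. By \eqref{tors}, $\chi(M(\nu)^\vee)$ is the sum of the valuations of those factors in Lemma \ref{det} for which $n\be=\nu-\mu$ or $mn\delta=\nu-\mu$. The imaginary factors equal the unit $2(\kappa+2p^s)$. There is at most one real factor, and it tends to $n'/n\neq0$ as $s\to\infty$.
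\end{proof}

\subsection{Proof of Theorem \ref{weyl}}
Put $a=\langle\la+\rho,h_1\rangle$ and $b=\langle\mu+\rho,h_1\rangle$, so that $0<a,b<\kappa$. For $x\in\Z$, let $\sigma(x)=\pm1$ if $x\equiv\pm a$ modulo $2\kappa$, and $\sigma(x)=0$ otherwise. Consider a weight of level $\kappa$ and norm $|\la+\rho|^2$, with value $x$ on $h_1$. It has the form $w(\la+\rho)$ exactly if $\sigma(x)\neq0$, and then $\sigma(x)=\operatorname{sgn}(w)$.

Let $\be=\ve\al_1+m\delta$ with $\ve=\pm1$, and let $n\geq1$. Then $n'-n=\ve b+m\kappa$, and $\be$ is positive exactly if $n'>n$. The weight $\mu+\rho+n\be$ has norm $|\mu+\rho|^2+2nn'$ and value $b+2\ve n$ on $h_1$. So we introduce
\[
\mathcal T=\{(\ve,n,n'):\ n,n'\geq1,\ nn'=d,\ n'-n\equiv\ve b\bmod\kappa\},
\]
\[
\tau(\ve,n,n')=\sigma(b+2\ve n)\big(v_p(n')-v_p(n)\big).
\]
By Lemmas \ref{alt} and \ref{verma}, $[\ch Q]_\mu$ is the sum of $\tau$ over the triples in $\mathcal T$ with $n'>n$.

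No triple has $n=n'$. The involution $(\ve,n,n')\mapsto(-\ve,n',n)$ of $\mathcal T$ preserves $\tau$, because $b-2\ve n'\equiv-(b+2\ve n)$ modulo $2\kappa$ and $\sigma$ is odd. Therefore $2[\ch Q]_\mu=\sum_{\mathcal T}\tau$.

Now write $n=p^iu$ and $n'=p^ju'$ with $u,u'$ prime to $p$, and consider
\[
(\ve,\ p^iu,\ p^ju')\longmapsto\big((-1)^{i+j}\ve,\ p^ju,\ p^iu'\big).
\]
Since $p\equiv-1$ modulo $\kappa$, this preserves $\ve n$ and $\ve n'$ modulo $\kappa$. So it is an involution of $\mathcal T$ which changes the sign of $\tau$. Hence $[\ch Q]_\mu=0$ for every dominant $\mu<\la$.

Suppose that $Q\neq0$, and let $\mu$ be a maximal weight of $Q$. Then $\mu<\la$, and $\mu$ is dominant because $\ch Q$ is $W$-invariant. But $[\ch Q]_\mu$ is the length of $Q_\mu$, a contradiction. So the contravariant form is non-degenerate modulo $p$. \qed

\begin{cor}\label{tensor}
If $\la_0,\dots,\la_{f-1}$ are dominant of level $p-1$, then $L(\sum p^j\la_j)\cong\bigotimes_jV(\la_j)^{[j]}$.
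\end{cor}
\begin{proof}
Let $N$ be the tensor product, on which $x_\be(a)$ acts by $\bigotimes_jx_\be(a^{p^j})$. Let $x\in N$ be killed by all $e_\be^{(m)}$ with $\be>0$ and $m\geq1$. The operators $e_\be$ act through the first factor only.

A vector of $V(\la_0)$ killed by all $e_\be$, $\be>0$, is killed by the $e_\be^{(m)}$ with $1\leq m<p$. By Lemma \ref{current} (with $q=p$) and induction on $m$, it is killed by all $e_\be^{(m)}$ with $m\geq1$. So it is a multiple of $v$, by Theorem \ref{weyl}. Repeating this for the remaining factors shows that $x$ is a multiple of $v^{\otimes f}$.

Thus every non-zero graded submodule of $N$ contains $v^{\otimes f}$. The product form on $N$ is contravariant, and non-degenerate by Theorem \ref{weyl}. The orthogonal complement of such a submodule does not contain $v^{\otimes f}$, so it is zero. Hence $N$ is simple.
\end{proof}

Two non-negative integers with sum $q-1$ have complementary digits in base $p$. So the corollary applies to every dominant weight of level $q-1$, up to a multiple of $\delta$, which does not affect the action of $G(F)$.

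\section{Growth of invariants}\label{growth.sec}

Let $G=\SL_2$, and let $L=L(\La)$ with $\La$ dominant of level $q-1$. The lower bound compares coinvariants with conformal blocks, an idea taken from \cite{FKLMM01}. The upper bound uses the straightening argument of \cite{LP85,FS94}.

\begin{prop}\label{lower}
If $p$ is odd, there is $A>0$ with $\dim L^{K_n}\geq A\,c_p^{fn}$ for all $n\geq1$.
\end{prop}
\begin{proof}
Let $\la$ be dominant of level $p-1$, and let $V_\C$ be the corresponding simple module over $\C$. Put $\mathfrak g=\mathfrak{sl}_2(\C)$, and let $d_n(\la)$ be the dimension of the subspace killed by $\mathfrak g\otimes t^n\C[t]$. This subspace is defined over $\Q$ and meets $V_\Z(\la)$ in a saturated sublattice. The $n$-th congruence subgroup scheme is flat over $\Z$, so it fixes this sublattice. Reducing modulo $p$ and using Corollary \ref{tensor}, we get
\[
\dim L^{K_n}\geq\prod_jd_n(\la_j).
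\]
In particular $d_n(\la)$ is finite, by Theorem \ref{restriction}.

For $z\in\C^n$, put $\mathfrak a_z=\mathfrak g\otimes\prod_i(t^{-1}-z_i)\C[t^{-1}]$. By contravariance, $d_n(\la)=\dim V_\C/\mathfrak a_0V_\C$. The top degree components of the elements of $\mathfrak a_zV_\C$ span a space containing $\mathfrak a_0V_\C$. Hence $d_n(\la)\geq\dim V_\C/\mathfrak a_zV_\C$.

For distinct $z_i$, the last quotient is a $\mathfrak g^n$-module. For $0\leq m_i\leq p-1$, the multiplicity of $\boxtimes_i\operatorname{Sym}^{m_i}\C^2$ in it is the dimension of the space of conformal blocks of level $p-1$ on $\PP^1$ with weights $\langle\la,h_1\rangle,m_1,\dots,m_n$ \cite[Prop.~2.3]{Bea96}. By the fusion rules \cite{Bea96}, $d_n(\la)$ is therefore at least the coefficient of $[\langle\la,h_1\rangle]$ in the $n$-th power of
\[
X=\sum_{m=0}^{p-1}(m+1)[m]
\]
in the fusion ring of level $p-1$.

Multiplication by $X$ has a strictly positive matrix, because $[m']$ occurs in $[m]\cdot[|m-m'|]$. Its Perron--Frobenius eigenvalue is the value on $X$ of the positive character of the fusion ring, namely
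\[
\sum_{j=1}^{p}j\,\frac{\sin(j\pi/(p+1))}{\sin(\pi/(p+1))}=c_p .
\]
So $d_n(\la)\geq A'c_p^n$ for some $A'>0$.
\end{proof}

\begin{prop}\label{upper}
One has $\dim L^{K_n}\leq q^{2n-2}(q(q+1)/2)^{\lceil n/2\rceil}$ for all $n\geq1$.
\end{prop}
\begin{proof}
We first show that any $x\in L^{K_n}$ satisfies
\begin{equation}\label{alg}
e_{-\theta+j\delta}^{(m)}\,x=0\qquad\text{for all }j\geq n,\ m\geq1.
\end{equation}
This holds for $j\gg0$. If it holds for all indices larger than $j$, then Lemma \ref{current} shows that $a\mapsto x_{-\theta+j\delta}(a)x$ is a polynomial of degree less than $q$. It is constant on $\F_q$, hence constant. This proves \eqref{alg} by descending induction.

Put $y_j=e_{\theta-j\delta}$ and $v'=\dot s_1v$. Let $Y\subset L$ be the span of the vectors $\prod_{j\geq0}y_j^{(a_j)}v'$. We claim that those with $a_j+a_{j+1}\leq q-1$ for all $j$ already span $Y$. If $a_j+a_{j+1}\geq q$, then \eqref{rel} rewrites $y_j^{(a_j)}y_{j+1}^{(a_{j+1})}$ in terms of monomials of the same weight with larger $\sum_i i^2a_i$. Monomials involving a negative index kill $v'$, and there are only finitely many others of a given weight. So the rewriting terminates, which proves the claim.

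By \eqref{alg}, vectors involving some $y_j$ with $j\geq n$ are orthogonal to $L^{K_n}$. Grouping the indices $0,\dots,n-1$ in pairs, we find that the image of $Y$ in $(L^{K_n})^\vee$ has dimension at most $(q(q+1)/2)^{\lceil n/2\rceil}$.

Let $\Gamma_n\subset\SL_2(\F_q[t^{-1}])$ be the principal congruence subgroup of level $t^{-n}$, and let $N_1\subset\Gamma_1$ be the subgroup of upper unipotent matrices. The adjoint of $\gamma\in\Gamma_n$ is the transpose $\gamma^*$ of $\gamma(t^{-1})$, which lies in $K_n$. The space $Y$ is stable under $N_1$ and contains $\SL_2(\F_q)v$. Let $\Sigma$ be a set of representatives for $\Gamma_1/\Gamma_nN_1$, so that $\#\Sigma\leq q^{2n-2}$. By Lemma \ref{cyclic}, $L$ is spanned by the $\Gamma_n\gamma Y$ with $\gamma\in\Sigma$. Hence $x\in L^{K_n}$ is determined by the linear forms $\langle\gamma^*x,-\rangle$ on $Y$, for $\gamma\in\Sigma$. Each $\gamma^*x$ lies in $L^{K_n}$, and the bound follows.
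\end{proof}

\section{Consequences for automorphic forms}\label{global.sec}

We return to a general $G$ and prove Theorem \ref{global}. By \cite{Fal03}, the line bundle $\cL$ exists for families of pointed curves. Its pullback to the affine Grassmannian $\Gr$ at any point of the curve is $\cL_{\La_0}$.

\begin{proof}[Proof of Theorem \ref{global}]
(1) The uniformization map $\Gr\to\Bun_G$ at a rational point is defined over $\F_q$, and it is surjective on geometric points \cite{DS95}. If $f_s=0$, then the pullback of $s$ to $\Fl$ vanishes by Theorem \ref{span}. As $\Bun_G$ is reduced, $s=0$.

For the dimension, lift the pointed curve to the Witt vectors $\mathbb W$ of $\F_q$. The corresponding stack of bundles is smooth over $\mathbb W$ with geometrically connected fibers. The space $H$ of sections of $\cL^{q-1}$ on the generic fiber has dimension equal to the Verlinde number \cite{Fal94}. The order of vanishing along the special fiber defines a norm on $H$, whose unit ball $M$ is the module of integral sections. So $M$ is free of rank $\dim H$, and $M/p$ injects into the sections on the special fiber.

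(2) Let $y$ be a place with residue field $\F_{q'}$. Modifying a given rational bundle at $y$, we pull $f_s$ back to a function $\phi$ on $\Fl(\F_{q'})$. It is constant on the rational lines of type $s_i$ for $i\neq0$.

A rational line of type $s_0$ gives a map $\operatorname{Res}_{\F_{q'}/\F_q}\PP^1\to\Bun_G$, along which $\cL$ has multidegree $(1,\dots,1)$. So on this line $\phi$ is given by a binary form of degree $(q-1)(1+q+\dots+q'/q)=q'-1$. For $0\leq i\leq q'-1$ we have $\sum_{a,b\in\F_{q'}}a^ib^{q'-1-i}=0$. Hence the sum of $\phi$ over the line is zero.

Let $T_w$ be the operator of summation over the points in relative position $w$. We have shown that $T_{s_0}\phi=-\phi$, and that $T_{s_i}\phi=q'\phi=0$ for $i\neq0$. Thus $T_w\phi=0$ unless $w\in\{1,s_0\}$. For $\nu\neq0$, the variety $\Gr_{\leq\nu}$ is a union of Iwahori cells, including those indexed by $1$ and $s_0$. So the sum of $\phi$ over its rational points is zero. These vanishing conditions define the supersingular character of the spherical Hecke algebra; see \cite{Her11,Cas22}.

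(3) Let $F$ be the completion at a rational place, and let $h$ be an adelic point of $G$. The pullback of $s$ along $\Gr\to\Bun_G$, $g\mapsto hg$, is a linear form $\varphi_h$ on $V((q-1)\La_0)$ with $f_s(hg)=\varphi_h(gv)$ for $g\in G(F)$. So every linear relation among the vectors $gv$ holds among the right translates $gf_s$. By Theorem \ref{span}, $gv\mapsto gf_s$ defines a surjection from $V((q-1)\La_0)$ onto the representation generated by $f_s$. The last assertion follows from Theorems \ref{restriction} and \ref{weyl}.
\end{proof}

\appendix
\section{Vanishing of homology in dominant weights}\label{app}

Let $G=\SL_2$. The following statement is an affine analogue of the vanishing of extensions between Weyl modules and dual Weyl modules. We deduce it from the cohomology of Schubert varieties by exchanging the two poles of $\PP^1$.

\begin{prop}\label{vanish}
If $\mu<\la$ are dominant weights, then $\operatorname{Tor}_*^{U_k^-}(k,V(\la))_\mu=0$.
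\end{prop}
\begin{proof}
Let $\cU$ be the strictly negative loop group, consisting of the polynomial loops in $t^{-1}$ which are lower unipotent at $\infty$. It maps isomorphically onto the big cell of $\Fl$, which is the non-vanishing locus of the section of $\cL_\rho$ dual to the highest weight vector \cite[\S\S3--4]{HLR24}. So $\cU_w:=\cU\cap S_w$ is affine, with coordinate ring $\operatorname{colim}_nH^0(S_w,\cL_{n\rho})$. The graded duals of these rings increase with $w$, and their union is the algebra $U_k^-$.

Let $T'=T\times\Gm$, with $\Gm$ acting by loop rotation, and put $\cX=[(T'\ltimes\cU)\backslash\Fl]$. By uniformization \cite{DS95}, this is the stack of $\SL_2$-bundles on $\PP^1$ with lines in the fibers at $0$ and $\infty$, modulo rotations. Let $\la,\mu$ be any two dominant weights of the same level. After twisting $\cL_\la$ by the character $\mu$, the central $\Gm$ acts trivially, and we obtain a line bundle $\cL_{\la,\mu}$ on $\cX$.

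We compute its cohomology by descent along $[T'\backslash\Fl]\to\cX$. The $n$-th term of the descent complex is
\[
R\lim_w\Big(\mathcal O(\cU_w)^{\otimes n}\otimes R\Gamma(S_w,\cL_\la)\otimes k_\mu\Big)^{T'} .
\]
The higher cohomology of $\cL_\la$ on $S_w$ vanishes. The system of invariants is eventually constant, with value the dual of the finite dimensional space $((U_k^-)^{\otimes n}\otimes V(\la))_\mu$. So the descent complex is dual to the bar complex, and
\begin{equation}\label{coh}
H^i(\cX,\cL_{\la,\mu})\cong\operatorname{Tor}_i^{U_k^-}(k,V(\la))_\mu^\vee .
\end{equation}

Let $\iota$ be the involution of $\cX$ which pulls a bundle back along $t\mapsto t^{-1}$ and dualizes it. It sends a transition matrix $g(t)$ to the transpose of $g(t^{-1})$. We claim that
\[
\iota^*\cL_{\la,\mu}\cong\cL_{\mu,\la}.
\]

A line bundle on $\cX$ is determined by its degrees on the two Schubert lines of $\Fl$ and by the character of $T'$ at the base point. Indeed, the degrees determine the pullback to $\Fl$ \cite{Mat88,Fal03}. Functions on $\Fl$ are constant, so two linearizations differ by a character of $T'\ltimes\cU$. Such a character is trivial on $\cU$, because $T'$-invariant functions on $\cU$ are constant.

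The character of $\cL_{\la,\mu}$ at the base point is $\mu-\la$. The involution $\iota$ fixes this point and inverts $T'$, so the characters in the claim agree. Next, let $H_i\cong\SL_2$ be generated by the root groups for $\pm\al_i$, with Borel subgroups $B_i^\pm$. Consider the natural map
\[
[B_i^-\backslash H_i/B_i^+]=[H_i\backslash(\PP^1\times\PP^1)]\longrightarrow\cX.
\]
The pullback of $\cL_{\la,\mu}$ has bidegree $(\langle\mu,h_i\rangle,\langle\la,h_i\rangle)$. The involution $\iota$ induces transposition on $H_i$, which exchanges the two degrees. This proves the claim.

By \eqref{coh}, we obtain $\operatorname{Tor}_i^{U_k^-}(k,V(\la))_\mu\cong\operatorname{Tor}_i^{U_k^-}(k,V(\mu))_\la$. If $\mu<\la$, the right side vanishes, since all weights of the bar complex of $V(\mu)$ are $\leq\mu$.
\end{proof}

\end{document}
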